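# Hodge theory for inverse Kazhdan–Lusztig polynomials of matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every matroid we attach a graded vector space whose Poincaré polynomial is the inverse $Z$-polynomial, and we prove the hard Lefschetz theorem and the Hodge–Riemann relations for it. We deduce a "bottom-heavy" counterpart of the Dowling–Wilson top-heavy theorem, valid in every geometric lattice. We also deduce the conjectured unimodality of inverse $Z$-polynomials, including its equivariant form. The proof is linear algebra on the lattice of flats and uses no Chow rings. It also gives a short proof that Kazhdan–Lusztig polynomials of matroids have non-negative coefficients.

## 1. Introduction

### 1.1. Overview

The Kazhdan–Lusztig polynomial $P_{\mathsf M}(t)$ and the $Z$-polynomial $Z_{\mathsf M}(t)$ of a matroid are defined by a recursion with heavy cancellation [EPW, PXY]. For braid matroids and Dowling geometries, Ferroni and Larson showed that the coefficients count series-parallel matroids, possibly with group labels [FL1, FL2]. For a general matroid, their non-negativity comes from the singular Hodge theory of Braden, Huh, Matherne, Proudfoot, and Wang [BHMPW]. That theory also shows that $Z_{\mathsf M}(t)$ is unimodal and proves the top-heavy conjecture of Dowling and Wilson: in rank $r$, the numbers $W_k$ of flats of rank $k$ satisfy
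$$W_k\le W_j\qquad\text{whenever } k\le j\le r-k. \tag{1}$$
Ferroni and Larson emphasize how much machinery such proofs require, and they point to the problem of interpreting the coefficients concretely.

We develop a second Hodge theory for matroids, attached to the *inverses* of $P$ and $Z$. It is built by taking kernels and cokernels of maps between adjacent flats, and it gives new inequalities for all geometric lattices.

### 1.2. Inverse Kazhdan–Lusztig polynomials of matroids

Let $\mathsf M$ be a loopless matroid of rank $r$, with lattice of flats $\mathcal L$ and Möbius function $\mu$. The *inverse Kazhdan–Lusztig polynomial* $Q_{\mathsf M}(t)$ of Gao and Xie [GX] is defined by requiring $(-1)^{\operatorname{rk}}Q$ to be the inverse of $P$ in the incidence algebra of $\mathcal L$. The *inverse $Z$-polynomial* $Y_{\mathsf M}(t)$ is obtained from $Z$ in the same way [FMSV]. Inverting the definition of $Z$ shows that these polynomials are determined by three properties:

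1. If $r=0$, then $Q_{\mathsf M}(t)=1$.
2. If $r>0$, then $\deg Q_{\mathsf M}(t)<r/2$.
3. The polynomial
$$Y_{\mathsf M}(t)=\sum_{F\in\mathcal L}t^{r-\operatorname{rk}F}\,|\mu(F,\hat1)|\,Q_{\mathsf M|F}(t)$$
is palindromic of degree $r$.

Suppose that a finite group $\Gamma$ acts on $\mathsf M$. The equivariant polynomials $Q^\Gamma_{\mathsf M}(t)$ and $Y^\Gamma_{\mathsf M}(t)$ are characterized in the same way [GLX]. One replaces $|\mu(F,\hat 1)|$ by the top cohomology $\operatorname{Fl}(F,\hat1)$ of the open interval, and sums over orbits of flats with induction from stabilizers.

### 1.3. Earlier work

The non-negativity of $Q^\Gamma_{\mathsf M}(t)$ is [BHMPW, Theorem 1.5]. Gao, Ruan, and Xie [GRX] conjectured that $Y_{\mathsf M}(t)$ is unimodal and log-concave, and proved this for sparse paving matroids. Gao, Li, and Xie conjectured equivariant unimodality [GLX, Conjecture 1.2]. By contrast, $P_{\mathsf M}(t)$ need not be unimodal [CL].

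Several of our tools have known antecedents.

- The representations of Section 2.3 follow the quivers that Khoroshkin and Varchenko used for $D$-modules on hyperplane arrangements [KV].
- Our pure representations play the role of Ringel's tilting modules [Ri]. Section 3.4 adapts the theory of linear tilting complexes [MO].
- The construction in Section 3.1 is modelled on Beilinson's gluing [Be]. Its numerical counterpart is the deletion formula of Braden, Ferroni, Matherne, and Nepal [BFMN], the inverse version of [BV].
- The deformation argument in Section 3.2 is that of de Cataldo–Migliorini [dCM] and Elias–Williamson [EW].

A different simplification of singular Hodge theory is due to Amini, Huh, and Larson [AHL].

### 1.4. Main results

For $0\le k\le r$, put
$$m_k=\sum_{\operatorname{rk}F=k}|\mu(\hat0,F)\,\mu(F,\hat1)|.$$

**Theorem 1.1.** *For every matroid of rank $r$,*
$$m_{r-k}\le m_j\qquad\text{whenever } k\le j\le r-k.$$
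*The same holds if both sums are restricted to the flats in any order ideal of $\mathcal L$.*

To see that this mirrors (1), let $\beta$ be the flag $h$-vector of $\mathcal L$ and let $[r-1]=\{1,\dots,r-1\}$. For $0<k<r$,
$$W_k=\beta(\varnothing)+\beta(\{k\}),\qquad m_k=\beta([r-1])+\beta([r-1]\setminus\{k\}).$$
So Theorem 1.1 compares the complements of the sets compared in (1), with ranks reversed. In rank three, $m_1-m_2=W_2-W_1$, and both statements become the de Bruijn–Erdős theorem. The inequality $m_{r-k}\le m_k$ is an equality for projective geometries. We do not know of an earlier appearance of Theorem 1.1, even for realizable matroids.

We derive it from the following result.

**Theorem 1.2.** *Every loopless matroid $\mathsf M$ of rank $r$ has a canonical graded real vector space $\mathcal Y(\mathsf M)=\bigoplus_{k=0}^r\mathcal Y^{2k-r}$, with a nondegenerate symmetric form and a self-adjoint operator $N$ of degree two. Any finite group $\Gamma$ acting on $\mathsf M$ acts on $\mathcal Y(\mathsf M)$, preserving these structures, and the following hold.*

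1. *The representation $\mathcal Y^{2k-r}$ is the coefficient of $t^k$ in $Y^\Gamma_{\mathsf M}(t)$.*
2. *(Hard Lefschetz.) For $k\le r/2$, the map $N^{r-2k}\colon\mathcal Y^{2k-r}\to\mathcal Y^{r-2k}$ is an isomorphism.*
3. *(Hodge–Riemann.) For $k\le r/2$, we have $(-1)^k\langle x,N^{r-2k}x\rangle>0$ for every nonzero $x\in\mathcal Y^{2k-r}$ with $N^{r-2k+1}x=0$.*
4. *There is an $N$-stable subrepresentation whose piece of degree $r-2k$ is isomorphic to $\bigoplus_{\operatorname{rk}F=k}\operatorname{Fl}(\hat0,F)\otimes\operatorname{Fl}(F,\hat1)$.*

**Corollary 1.3.** *For every loopless matroid with a finite group action and every $1\le k\le r/2$, the representation $[t^{k-1}]Y^\Gamma_{\mathsf M}(t)$ embeds in $[t^k]Y^\Gamma_{\mathsf M}(t)$. In particular, $Y_{\mathsf M}(t)$ is unimodal.*

The only external inputs to our proofs are two classical results on the topology of posets [Fo, WW]. The same argument recovers the non-negativity of $Q_{\mathsf M}(t)$ and $P_{\mathsf M}(t)$, which is due to [BHMPW].

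Our model describes the coefficients as dimensions. It does not give a set of objects that they count, so the general interpretation problem of [FL1] remains open. We also do not settle the log-concavity of $Y_{\mathsf M}(t)$.

## 2. Background

Throughout, $\mathcal L$ is a finite geometric lattice, and $F\lessdot G$ means that $G$ covers $F$. Vector spaces are real and finite-dimensional.

### 2.1. Flag spaces

For $F\le G$, let $\operatorname{Fl}(F,G)$ be the span of the maximal chains of $[F,G]$, modulo the following relations: the sum of all maximal chains that agree with a given one away from a given interior rank is zero. For $F<G$, this is the top reduced cohomology of the open interval. The lower cohomology vanishes by Folkman's theorem [Fo], so $\dim\operatorname{Fl}(F,G)=|\mu(F,G)|$.

If $\mathcal P$ is an order ideal of $[F,G]$, then extending chains by one step makes $\bigoplus_{H\in\mathcal P}\operatorname{Fl}(F,H)$ into a complex, graded by rank.

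**Lemma 2.1.** *Let $F<G$.*

1. *For $\mathcal P=[F,G]$, this complex is exact.*
2. *Let $e$ be an atom with $e\le G$ and $e\not\le F$. For $\mathcal P=\{H\in[F,G]:e\not\le H\}$, the complex is exact except in rank $\operatorname{rk}G-1$.*

*Proof.* Filter the reduced cochains of $\mathcal P\setminus\{F\}$ by the rank of the top element of a chain. By Folkman's theorem, the first page of the spectral sequence is our complex, in a single row. Hence the complex computes the reduced cohomology of $\mathcal P\setminus\{F\}$.

In the first case this poset is a cone. In the second, $\mathcal P$ is a geometric lattice with the upper interval of the atom $F\vee e$ removed. By Wachs and Walker [WW], such a poset is pure and shellable, of rank one less than the lattice. $\square$

### 2.2. The Hodge–Riemann relations

Let $U=\bigoplus_{j\in\mathbb Z}U^j$ carry a nondegenerate symmetric form pairing $U^j$ with $U^{-j}$, and a self-adjoint operator $N$ of degree two. For $j\ge 0$, call $u\in U^{-j}$ *primitive* if $N^{j+1}u=0$. We say that $(U,N)$ satisfies $\mathrm{HR}(m)$ if:

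- $U^j=0$ unless $j\equiv m\pmod 2$;
- $N^j\colon U^{-j}\to U^j$ is bijective for all $j\ge0$ (hard Lefschetz);
- $(-1)^{(m-j)/2}\langle u,N^ju\rangle>0$ for every nonzero primitive $u\in U^{-j}$.

This property passes to orthogonal direct sums and summands, and it is open in $N$. Since signatures are locally constant, it persists along any continuous path of operators that satisfy hard Lefschetz.

Let $U_+$ and $U_-$ be copies of $U$ with degrees raised and lowered by one. Give $U_+\oplus U_-$ the form $\langle(a,b),(a',b')\rangle=\langle a,b'\rangle+\langle b,a'\rangle$.

**Lemma 2.2.** *If $(U,N)$ satisfies $\mathrm{HR}(m)$, then $U_+\oplus U_-$, with the operator $(a,b)\mapsto(Na+b,Nb)$, satisfies $\mathrm{HR}(m+1)$.*

*Proof.* By the Lefschetz decomposition, we may assume that $U$ is generated by one primitive vector $u\in U^{-i}$. The primitive vectors of $U_+\oplus U_-$ are then the multiples of $(0,u)$ and, if $i>0$, of $(-iu,Nu)$. The forms in question take the values $(i+1)\langle u,N^iu\rangle$ and $-(i+1)\langle u,N^iu\rangle$ on these two vectors. $\square$

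### 2.3. Representations of geometric lattices

**Definition 2.3.** A *representation* $V$ of $\mathcal L$ consists of graded spaces $V_F$ for $F\in\mathcal L$, together with maps of degree one
$$d_{GF}\colon V_F\to V_G,\qquad \partial_{FG}\colon V_G\to V_F\qquad(F\lessdot G).$$
Write $d$ and $\partial$ for their sums, acting on $\bigoplus_FV_F$. We require:

- **(R1)** $d^2=0$ and $\partial^2=0$;
- **(R2)** $\partial_{FG}d_{GF}=0$ for every $F\lessdot G$;
- **(R3)** the operator $N=d\partial+\partial d$ maps each $V_F$ to itself.

A *morphism* is a family of maps of degree zero commuting with $d$ and $\partial$. We call $V$ *self-dual* if each $V_F$ is given a nondegenerate symmetric form, pairing degrees $j$ and $-j$, for which $\partial$ is adjoint to $d$.

The operator $N$ commutes with $d$ and $\partial$. By (R2), its restriction to $V_G$ is $\sum_{H\lessdot G}d_{GH}\partial_{HG}$.

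Two distinct flats with a common lower cover also have a common upper cover. Therefore (R2) and (R3) together say that, for all $H,H'\lessdot G$,
$$\partial_{H'G}d_{GH}=\begin{cases}-d_{H'F}\,\partial_{FH}&\text{if }H\ne H'\text{ and }F=H\wedge H'\lessdot H,\\ 0&\text{otherwise.}\end{cases}\tag{2}$$
The right side involves only flats strictly below $G$. In particular, representations restrict to lower intervals.

Let $V_G^{(i)}$ be the direct sum of the spaces $V_F$ with $F\le G$ and $\operatorname{rk}F=\operatorname{rk}G-i$. We call $V$ *free* if the first sequence below is exact for every $G$, and *cofree* if the second is:
$$V_G^{(2)}\xrightarrow{\,d\,}V_G^{(1)}\xrightarrow{\,d\,}V_G,\qquad\qquad V_G\xrightarrow{\,\partial\,}V_G^{(1)}\xrightarrow{\,\partial\,}V_G^{(2)}.$$
The *stalk* at $G$ is $\overline V_G=V_G/dV_G^{(1)}$, and the *costalk* is $\ker(\partial|_{V_G})$. For self-dual $V$, freeness and cofreeness are equivalent, and the costalk is dual to the stalk.

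**Lemma 2.4.** *Let $V$ be free, and choose graded lifts of its stalks. Applying the maps $d$ along chains gives isomorphisms*
$$\bigoplus_{F\le G}\overline V_F\otimes\operatorname{Fl}(F,G)\xrightarrow{\ \sim\ }V_G,$$
*compatible with $d$, where $\operatorname{Fl}(F,G)$ has degree $\operatorname{rk}G-\operatorname{rk}F$.*

*Proof.* The map is well defined by (R1). For $F<G$, the space $\operatorname{Fl}(F,G)$ is the cokernel of $\bigoplus_E\operatorname{Fl}(F,E)\to\bigoplus_H\operatorname{Fl}(F,H)$, where $E$ and $H$ have corank two and one in $G$. By induction on $G$, the summands with $F<G$ therefore map isomorphically onto $V_G^{(1)}/dV_G^{(2)}$. By freeness this is $dV_G^{(1)}$, and the lift of $\overline V_G$ is a complement. $\square$

**Lemma 2.5.** *If $U$ is free and $W$ is cofree, then every morphism $f\colon U\to W$ defined on an order ideal of $\mathcal L$ extends to $\mathcal L$.*

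*Proof.* Suppose that $f$ is defined below $G$. For $x\in U_G^{(1)}$, put $f(dx)=d(fx)$. This is well defined because $U$ is free, and it commutes with $\partial$ by (2). Now let $y$ run over a homogeneous basis of a complement to $dU_G^{(1)}$ in $U_G$. We have $\partial f\partial y=0$, so by cofreeness we can choose $f(y)\in W_G$, of the same degree as $y$, with $\partial f(y)=f\partial y$. $\square$

### 2.4. Pure representations

**Definition 2.6.** A representation $V$ is *pure* if it is free and self-dual, $V_{\hat0}=\mathbb R$ in degree zero with the standard form, and all its other stalks lie in negative degrees. The last condition says equivalently that the other costalks lie in positive degrees.

For pure $V$ and $G\ne\hat0$, the maps $d$ and $\partial$ give
$$V_G\cong V_G^{(1)}/dV_G^{(2)}\ \text{ in degrees}\ge0\text{ of }V_G,\qquad V_G\cong\ker\big(V_G^{(1)}\to V_G^{(2)}\big)\ \text{ in degrees}\le0\text{ of }V_G.\tag{3}$$
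This is an explicit recursive recipe for $V$. The difficulty is to show that the two descriptions agree in degree zero and that the result is free.

**Lemma 2.7.** *Between two pure representations there is exactly one morphism that is the identity at $\hat0$, and it is an isometric isomorphism.*

*Proof.* It exists by Lemma 2.5. It is unique and bijective by (3) and induction on $G$. Its adjoint is a morphism in the other direction, and so equals its inverse. $\square$

**Lemma 2.8.** *Let $X$ be free and self-dual, with $X_{\hat0}=\mathbb R$ as in Definition 2.6. Suppose that $(X_G,N)$ satisfies $\mathrm{HR}(\operatorname{rk}G)$ for every $G$. Then $X$ has a pure orthogonal direct summand.*

*Proof.* We construct an orthogonal decomposition $X=U\oplus U'$ one flat at a time, beginning with $U_{\hat0}=X_{\hat0}$.

Suppose it is given below $G$, and let $I$ and $I'$ be the images of $U_G^{(1)}$ and $U_G'^{(1)}$ in $X_G$. Freeness gives $I\cap I'=0$. By (2), the map $\partial d$ on $X_G^{(1)}$ respects the decomposition, so $I\perp I'$.

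Let $I_0=I\cap I^\perp$. Since $I_0\cap I'=0$, there is a graded subspace $J\subseteq I'^\perp$ that pairs perfectly with $I_0$. Put $U_G=I\oplus J$. The vectors of $U_G$ orthogonal to $I$ are exactly those of $I_0$, and no nonzero vector of $I_0$ is orthogonal to $J$. Thus $U_G$ is nondegenerate.

Put $U'_G=U_G^\perp$. Then $I\subseteq U_G$ and $I'\subseteq U'_G$, so $d$ respects the decomposition. By adjointness, so does $\partial$.

The costalk of $U$ at $G$ is $I_0$, which is isotropic and is killed by $N=d\partial$. It vanishes in negative degrees by hard Lefschetz, and in degree zero by the Hodge–Riemann relations. Hence $U$ is pure. $\square$

## 3. Proof of the main results

**Theorem 3.1.** *Every finite geometric lattice has a pure representation $\mathcal Y$, and $(\mathcal Y_G,N)$ satisfies $\mathrm{HR}(\operatorname{rk}G)$ for every flat $G$.*

We induct on the number of atoms. If there are none, take $\mathcal Y=\mathbb R$. Otherwise, fix an atom $e$. Let $\mathcal L'\subseteq\mathcal L$ consist of the joins of atoms other than $e$.Both $\mathcal L'$ and $[e,\hat1]$ are geometric lattices with fewer atoms. Let $V$ and $W$ be their pure representations, extended by zero to $\mathcal L$. Thus $V_G$ satisfies $\mathrm{HR}(\operatorname{rk}G)$ and $W_G$ satisfies $\mathrm{HR}(\operatorname{rk}G-1)$. We will glue $V$ to two copies of $W$ and apply Lemma 2.8.

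### 3.1. Adding an atom

For $G\ge e$, put
$$R_G=\bigoplus_{H\lessdot G,\ e\not\le H}V_H .$$
The total space of $R$ is $\bigoplus_{H\not\ge e}V_H$. Let $d$ and $\partial$ on $R$ be the components of the maps of $V$ between flats that do not lie above $e$.

**Lemma 3.2.** *$R$ is a free self-dual representation of $[e,\hat1]$.*

*Proof.* Self-duality is inherited from $V$. So is (R1), because the flats not above $e$ form an order ideal.

For (R2), take summands $V_H$ and $V_{H'}$ of $R_G$. If $H=H'$, use (R2) for $V$. If $H\ne H'$, their only common cover is $G$, which lies above $e$ and so does not contribute.

For (R3), the Laplacian $d\partial+\partial d$ of $R$ differs from that of $V$ only by terms $\partial_{H'G}d_{GH}$ with $G\ge e$. Such terms preserve $R_G$.

It remains to prove freeness. The spaces $R_G^{(2)},R_G^{(1)},R_G$ are the top three terms of the complex $\bigoplus_{H\le G,\ e\not\le H}V_H$. By Lemma 2.4 for $V$, this is a direct sum of complexes as in Lemma 2.1(2). $\square$

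Since $R_e=\mathbb R=W_e$, Lemma 2.5 gives a morphism $\pi\colon R\to W$ that is the identity at $e$. Its adjoint $\iota\colon W\to R$ is also a morphism.

We view $\iota$ as a map $W\to V$. We view $\pi$ as a map $V\to W$ that vanishes on $V_G$ for $G\ge e$. Then
$$\pi d=d\pi,\qquad \partial\iota=\iota\partial.\tag{4}$$
Moreover, $\pi\partial-\partial\pi$ vanishes on $V_H$ for $H\not\ge e$ and maps $V_G$ to $W_G$ for $G\ge e$. Its adjoint $\alpha=d\iota-\iota d$ maps $W_G$ to $V_G$.

Let $X=V\oplus W_+\oplus W_-$. Give it the orthogonal sum of the form on $V$ and the form of Section 2.2 on $W_+\oplus W_-$. Define maps of degree one by
$$d(v,a,b)=(dv,\ \pi v-da,\ -db),\qquad \partial(v,a,b)=(\partial v+\iota b,\ -\partial a,\ -\partial b).$$

**Lemma 3.3.** *$X$ is a free self-dual representation of $\mathcal L$. For every $G$, the map $\partial$ is injective on $X_G$ in negative degrees.*

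*Proof.* The two maps are adjoint, and (4) gives (R1). Condition (R2) follows from the same condition for $V$ and $W$, since $\pi$ takes values in $W_+$ while $\iota$ is applied to $W_-$. A direct computation gives
$$N(v,a,b)=(Nv+\alpha b,\ \ \alpha^*v+Na+\pi\iota b,\ \ Nb),\tag{5}$$
which proves (R3).

*Freeness.* We check exactness at $G$ in three cases.

- If $G\not\ge e$, then $X=V$ on $[\hat0,G]$.
- If $G\ge e$ and $G\in\mathcal L'$, then $W_+$ is a subcomplex for $d$ with quotient $V\oplus W_-$. Both are exact at the required spot, hence so is $X$.
- If $G\notin\mathcal L'$, then $e$ is a coloop of $G$. The other atoms of $G$ span a flat $H\lessdot G$, and $F\mapsto F\vee e$ is an isomorphism $[\hat0,H]\to[e,G]$. Below $G$, the representation $V$ is supported on $[\hat0,H]$, and $R$ is a copy of it. So $R$ is pure on $[e,G]$, and $\pi$ is an isomorphism there by Lemma 2.7. The complex $V\oplus W_+$ on $[\hat0,G]$ is the cone of this isomorphism, so it is exact. The remaining summand $W_-$ is exact at the required spot.

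*Injectivity.* For $G\not\ge e$, this is the purity of $V$. For $G=e$, the negative part of $X_e$ is $(W_-)_e$, on which $\iota$ is injective.

Let $G>e$, and suppose that $(v,a,b)\in X_G$ has negative degree and is killed by $\partial$. Then $a$ and $b$ lie in the costalk of $W$ at $G$, in degrees at most zero, so they vanish. It follows that $\partial v=0$, and so $v=0$. $\square$

### 3.2. The deformation argument

Let $\eta(v,a,b)=(0,b,0)$. This operator has degree two, is self-adjoint, and commutes with $d$ and $\partial$. Put $N_\zeta=N+\zeta\eta$.

**Proposition 3.4.** *For all $\zeta\ge0$ and all $G$, the pair $(X_G,N_\zeta)$ satisfies $\mathrm{HR}(\operatorname{rk}G)$.*

*Proof.* We induct on $G$. If $G\not\ge e$, then $X_G=V_G$ and there is nothing to prove. Let $G\ge e$. The parity condition holds by construction.

We first prove hard Lefschetz. Let $j\ge1$, and suppose that $x=(v,a,b)\in X_G^{-j}$ satisfies $N_\zeta^jx=0$. The maps
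$$x\mapsto\partial x\in X_G^{(1)}\qquad\text{and}\qquad x\mapsto b\in W_G$$
intertwine $N_\zeta$ with $N_\zeta$ and with $N$, respectively. Hence $\partial x$ and $b$ are primitive of degree $-(j-1)$. Since $N=d\partial$ on $X_G$,
$$0=\langle x,N_\zeta^jx\rangle=\langle\partial x,N_\zeta^{j-1}\partial x\rangle+\zeta\,\langle b,N^{j-1}b\rangle .$$
Both $(X_G^{(1)},N_\zeta)$ and $(W_G,N)$ satisfy $\mathrm{HR}(\operatorname{rk}G-1)$, so the two terms on the right cannot have opposite signs. The first term therefore vanishes, which forces $\partial x=0$. By Lemma 3.3, $x=0$. Since $X_G^{-j}$ and $X_G^j$ are dual, hard Lefschetz holds for every $\zeta\ge0$.

It now suffices to prove the Hodge–Riemann relations for one value of $\zeta$. Conjugate $N_\zeta$ by the isometry $(v,a,b)\mapsto(v,\zeta^{-1/2}a,\zeta^{1/2}b)$. By (5), the result is
$$(v,a,b)\mapsto\big(Nv+\zeta^{-1/2}\alpha b,\ \ \zeta^{-1/2}\alpha^*v+Na+b+\zeta^{-1}\pi\iota b,\ \ Nb\big).$$
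As $\zeta\to\infty$, this tends to $(v,a,b)\mapsto(Nv,\ Na+b,\ Nb)$. The limit satisfies $\mathrm{HR}(\operatorname{rk}G)$, by the hypothesis on $V$ and Lemma 2.2. By openness, so does $N_\zeta$ for large $\zeta$. $\square$

*Proof of Theorem 3.1.* By Proposition 3.4 with $\zeta=0$ and Lemma 2.8, $X$ has a pure orthogonal summand $\mathcal Y$. This summand inherits the property $\mathrm{HR}(\operatorname{rk}G)$ at each $G$. $\square$

### 3.3. Inverse $Z$-polynomials and the bottom-heavy theorem

*Proof of Theorem 1.2.* Let $\mathcal Y$ be the pure representation of the lattice of flats of $\mathsf M$, and put $\mathcal Y(\mathsf M)=\mathcal Y_{\hat1}$. By Lemma 2.7 it is canonical, so $\Gamma$ acts. Parts 2 and 3 are Theorem 3.1.

By Lemma 2.4, the degrees of $\mathcal Y_G$ are at most $\operatorname{rk}G$, and by duality they are at least $-\operatorname{rk}G$. Define polynomials with coefficients in representations of the stabilizer $\Gamma_G$ by
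$$y_G(t)=\sum_k\mathcal Y_G^{\,2k-\operatorname{rk}G}\,t^k,\qquad q_G(t)=\sum_k\overline{\mathcal Y}_G^{\,2k-\operatorname{rk}G}\,t^k .$$
Purity says that $q_{\hat0}=1$ and that $\deg q_G<\frac12\operatorname{rk}G$ for $G\ne\hat0$. Self-duality says that $y_G$ is palindromic.

Choose the lifts of the stalks equivariantly. Lemma 2.4 then gives
$$y_G(t)=\bigoplus_{F\le G}t^{\operatorname{rk}G-\operatorname{rk}F}\,q_F(t)\otimes\operatorname{Fl}(F,G).\tag{6}$$
These are the three properties of Section 1.2. Hence $q_G$ and $y_G$ are the equivariant inverse Kazhdan–Lusztig polynomial and inverse $Z$-polynomial of $\mathsf M|G$. This proves part 1, and also the non-negativity of $Q^\Gamma_{\mathsf M}(t)$.

For part 4, let $B_F=\mathcal Y_F^{-\operatorname{rk}F}$ be the lowest piece of $\mathcal Y_F$. By (6), the top coefficient of $y_F$ is $\operatorname{Fl}(\hat0,F)$, so $B_F\cong\operatorname{Fl}(\hat0,F)$ by duality. For degree reasons, $B_F$ meets the image of $d$ trivially, so it is part of the lift of the stalk at $F$.

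Let $\mathcal I$ be an order ideal of $\mathcal L$. Let $\mathcal N\subseteq\mathcal Y$ be the smallest $d$-stable family of subspaces containing $B_F$ for all $F\in\mathcal I$. By Lemma 2.4,
$$\mathcal N_{\hat1}\cong\bigoplus_{F\in\mathcal I}B_F\otimes\operatorname{Fl}(F,\hat1),\tag{7}$$
and the summand indexed by $F$ has degree $r-2\operatorname{rk}F$.

We claim that $\mathcal N$ is also stable under $\partial$. We have $\partial B_G\subseteq\bigoplus_{H\lessdot G}B_H$ for degree reasons, and $\mathcal I$ is an order ideal. For the rest of $\mathcal N_G$, which is spanned by the spaces $d_{GH}\mathcal N_H$, use (2) and induction on $G$.

Therefore $\mathcal N_{\hat1}$ is stable under $N$. Taking $\mathcal I=\mathcal L$ proves part 4. $\square$

*Proof of Theorem 1.1 and Corollary 1.3.* We may delete loops. Let $k\le j\le r-k$. By hard Lefschetz, the map
$$N^{r-k-j}\colon\mathcal Y^{2k-r}\to\mathcal Y^{r-2j}$$
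is injective. By (7), it restricts to an injection
$$\bigoplus_{F\in\mathcal I,\ \operatorname{rk}F=r-k}\operatorname{Fl}(\hat0,F)\otimes\operatorname{Fl}(F,\hat1)\ \hookrightarrow\bigoplus_{F\in\mathcal I,\ \operatorname{rk}F=j}\operatorname{Fl}(\hat0,F)\otimes\operatorname{Fl}(F,\hat1).$$
Taking dimensions gives Theorem 1.1. For the corollary, $N\colon\mathcal Y^{2k-2-r}\to\mathcal Y^{2k-r}$ is equivariant, and it is injective for $k\le r/2$. $\square$

**Example 3.5.** For the braid matroid $\mathsf K_n$, we have $m_{n-b}=(b-1)!\,c(n,b)$, where $c(n,b)$ is an unsigned Stirling number of the first kind. For $n=5$,
$$(m_0,\dots,m_4)=(24,60,70,50,24).$$
Here $Q_{\mathsf K_5}(t)=24+10t$ and $Y_{\mathsf K_5}(t)=24+60t+75t^2+60t^3+24t^4$. The subspace (7) has graded dimensions $24,50,70,60,24$ in increasing degree.

### 3.4. Non-negativity of Kazhdan–Lusztig polynomials

We close by recovering the following theorem of [BHMPW] from Theorem 3.1.

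**Proposition 3.6.** *The coefficients of $P_{\mathsf M}(t)$ are non-negative.*

*Proof.* Let $\mathcal Y^F\{s\}$ be the pure representation of $[F,\hat1]$, extended by zero to $\mathcal L$, with degrees raised by $s$. At $F$, its stalk and costalk are $\mathbb R$ in degree $s$. At $G>F$, its stalk lies in degrees less than $s$, and its costalk in degrees greater than $s$.

*A resolution.* Let $A$ be any free representation. By Lemma 2.5, each projection $A_F\to\overline A_F$ extends to a morphism $A\to\mathcal Y^F\otimes\overline A_F$. The sum of these morphisms is injective on stalks. By Lemma 2.4, it is injective with free cokernel. The stalks of the cokernel vanish in the lowest rank where those of $A$ do not.

Iterate this, starting from the free representation $\Delta$ with $\Delta_G=\operatorname{Fl}(\hat0,G)$ and $\partial=0$. We obtain a finite resolution
$$0\to\Delta\to T^0\to T^1\to\cdots,$$
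exact on stalks, in which each $T^i$ is a sum of representations $\mathcal Y^F\{s\}$ with $s\equiv\operatorname{rk}F\pmod2$. By Lemma 2.7, a morphism $\mathcal Y^F\{s\}\to\mathcal Y^F\{s\}$ is zero or invertible. After removing contractible summands, we may assume that all such components of the differential vanish.

*Stalks and costalks.* For $G\ne\hat0$, the complex of stalks of $T^\bullet$ at $G$ is exact. By Lemmas 2.4 and 2.1(1) and duality, each sequence $T^i_G\to(T^i)_G^{(1)}\to\cdots$ is exact except at its first term. Since $\partial=0$ on $\Delta$, it follows that the $i$-th cohomology of the complex of costalks at $G$ is $\Delta_G^{(i)}$, with degrees lowered by $i$. This vanishes for $i>\operatorname{rk}G$. Otherwise it lies in degree $\operatorname{rk}G-2i\ge-i$.

*Linearity.* We claim that every summand of $T^i$ has the form $\mathcal Y^G\{-i\}$. This holds for $G=\hat0$. Suppose that $\mathcal Y^G\{s\}$ occurs in $T^i$ with $s\ne-i$, and choose $G$ minimal.

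- If $s>-i$, summands based at flats $F<G$ contribute nothing of degree $s$ to the stalks at $G$ of $T^{i-1}$, $T^i$ or $T^{i+1}$. So the complex of stalks is not exact.
- If $s<-i$, they contribute nothing of degree $s$ to the corresponding costalks. So the complex of costalks has $i$-th cohomology in degree $s<-i$.

Both cases are impossible, which proves the claim.

*Conclusion.* Let $p_F(t)=\sum_kn_{F,k}t^k$, where $n_{F,k}\geq 0$ is the number of summands based at $F$ in $T^{\operatorname{rk}F-2k}$. Then $p_{\hat0}=1$. Taking Euler characteristics of stalks gives
$$\sum_{F\le G}(-1)^{\operatorname{rk}F}p_F(t)\,Q_{(\mathsf M|G)/F}(t)=0\qquad(G\ne\hat0).$$
Since $P$ is inverse to $(-1)^{\operatorname{rk}}Q$, we conclude that $p_F(t)=P_{\mathsf M|F}(t)$. $\square$
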